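\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dc}{\operatorname{dc}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Local-in-time existence of free-surface 3D Euler flow\\ with H\"older continuous initial vorticity}
\author{Claude}
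\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional free-boundary Euler equations without surface tension, starting from a smooth domain and assuming the Rayleigh-Taylor condition. We prove an a~priori estimate for initial velocities $u_0\in C^{1,\alpha}$, $0<\alpha<1/2$, whose normal component on the free boundary belongs to $C^{3/2+\alpha}+H^{2+\alpha}$. No Sobolev regularity is imposed on the vorticity, either near the boundary or in the interior. In bounded domains we deduce local existence and uniqueness, in particular for $u_0\in C^s$ with any $s>3/2$. We also show that the exponent $3/2+\alpha$ cannot be lowered.
\end{abstract}

\section{Introduction}
This paper is concerned with the initial value problem for the Euler equations
\begin{equation}\label{euler}
\p_t u+u\cdot\na u+\na p=-ge_3,\qquad \div u=0
\end{equation}
in a moving domain $\Omega(t)$, where $g\ge0$ is a constant. The boundary consists of a free part $\Gamma_1(t)$, which is carried by the fluid, and a rigid part $\Gamma_0$. We allow two choices of $\Omega=\Omega(0)$ and $\Gamma_1=\Gamma_1(0)$:
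\begin{itemize}
\item[(S)] the slab $\Omega=\TT^2\times(0,1)$, with $\Gamma_1=\{x_3=1\}$ and $\Gamma_0=\{x_3=0\}$;
\item[(D)] a smooth, bounded, connected domain $\Omega\subset\RR^3$, with $\Gamma_1=\p\Omega$ and $\Gamma_0=\emptyset$.
\end{itemize}
The boundary conditions are
\begin{equation}\label{bcs}
u\cdot e_3=0\ \text{ on }\Gamma_0,\qquad p=0\ \text{ on }\Gamma_1(t).
\end{equation}
With $n$ denoting the outer unit normal, we require that the pressure $p_0$ determined by the initial velocity $u_0$ obey the Rayleigh-Taylor condition
\begin{equation}\label{rt}
-\p_n p_0\ge\lambda>0\qquad\text{on }\Gamma_1 .
\end{equation}

Local existence in Sobolev spaces is due to Wu \cite{W1,W2} for irrotational flows. With vorticity it was established in \cite{L,CS,SZ,ZZ}, following the a~priori estimates of \cite{ChL}. Ebin \cite{E} showed that a sign condition such as \eqref{rt} is needed. Much of the later work asks how rough $u_0$ may be. Kukavica and O\.za\'nski \cite{KO} obtained an a~priori estimate in case (S), with $g=0$, when $u_0\in H^{2.5+\delta}$ and $\curl u_0\in H^{2+\delta}$ near $\Gamma_1$. The corresponding solutions were constructed in \cite{AKOT}. In Eulerian variables, Wang, Zhang, Zhao, and Zheng \cite{WZZZ} and Ifrim, Pineau, Tataru, and Taylor \cite{IPTT} need only $u_0\in H^s$ with $s>5/2$, and \cite{IPTT} proves well-posedness in the sense of Hadamard. The exponent $5/2$ is optimal in the Sobolev scale, already without a boundary \cite{BL1}. To our knowledge, the existence results below this exponent all concern special flows, chiefly irrotational ones; see \cite{IPT} and the references there.

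For a fixed boundary, on the other hand, it has been known since Lichtenstein and G\"unther that $u_0\in C^{1,\alpha}$ is enough, while $C^1$ is not \cite{BL2,EM}. Thus the vorticity need only be H\"older continuous, whereas the results above require $H^{1.5+\delta}$. Free-surface waves are dispersive, and this obstructs a H\"older theory. Alazard, Burq, and Zuily \cite{ABZ} showed that on a two-dimensional surface the linearized equation loses half a derivative in H\"older spaces. They solved the nonlinear irrotational problem with a loss of one derivative, for velocity traces in $C^s$ with $s>2$.

We show that H\"older continuity of the vorticity, up to the free boundary, is nevertheless sufficient. Our assumption is
\[
u_0\in C^{1,\alpha}(\overline\Omega),\qquad u_0\cdot n\in C^{3/2+\alpha}(\Gamma_1)+H^{2+\alpha}(\Gamma_1),
\]
with $\alpha>0$ arbitrarily small. It holds for every $u_0\in H^{2.5+\delta}$ and for every $u_0\in C^s$ with $s>3/2$. It puts no condition beyond $C^{1,\alpha}$ on the part of $u_0$ that is tangent to the boundary, so $\curl u_0$ need not lie in $H^\sigma$ for any $\sigma>\alpha$. We prove an a~priori estimate in both geometries (Theorem~\ref{thm_main}), and existence and uniqueness in case (D) (Theorem~\ref{thm_exist}). Theorem~\ref{thm_sharp} shows that an extra assumption on $u_0\cdot n$ is unavoidable and that the exponent $3/2+\alpha$ is sharp. In particular, the threshold for a Lipschitz bound in the H\"older scale is $s=3/2$.

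The proof rests on two observations. First, a wave of frequency $N$ lives at depth $N^{-1}$ and travels a distance $N^{-1/2}$ in unit time. We therefore measure the solution in $L^2$ on boxes of size $N^{-1/2}\times N^{-1/2}\times N^{-1}$. Passing from $L^\infty$ to these norms and back costs half a derivative. This is exactly the amount by which the waves generated by a $C^\alpha$ vorticity are smoother than the velocity. Second, the material derivatives of $u$ satisfy a wave equation \emph{inside} the fluid, which admits energy estimates with weights that are functions of the pressure. Material derivatives cost no regularity of the vorticity. This is the mechanism behind the analyticity of particle paths, and our formulas for their divergence and curl are of the type used in \cite{FZ}. Combining high-order energies with div-curl estimates goes back to \cite{ChL,CS}. As in \cite{KO}, there is only one energy estimate, and it is localized near the free boundary.

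The results have three limitations. The initial domain is smooth, as in \cite{KO,AKOT}, while \cite{WZZZ,IPTT} allow rough initial surfaces. Continuous dependence is obtained only in weaker norms. Finally, we construct solutions only in case (D), because the theory of smooth solutions that we quote from \cite{IPTT} is stated for that case. In case (S) our result is an a~priori estimate, as in \cite{KO}.

Section~\ref{sec_prelims} contains the statements, the norms, and the identities for material derivatives. Theorem~\ref{thm_main} is proved in Section~\ref{sec_proof}, and Theorems~\ref{thm_exist} and~\ref{thm_sharp} in Sections~\ref{sec_exist} and~\ref{sec_sharp}.

\section{Preliminaries}\label{sec_prelims}
\subsection{Lagrangian setting and the main theorems}
Let $\eta$ be the particle map, so that $\eta_t=u\circ\eta$ and $\eta(\cdot,0)=\id$, and put $v=\eta_t$ and $q=p\circ\eta$. Then \eqref{euler}--\eqref{bcs} read
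\begin{equation}\label{lagr}
(\na\eta)^T(\eta_{tt}+ge_3)=-\na q,\qquad\det\na\eta=1,\qquad q|_{\Gamma_1}=0,\qquad v\cdot e_3|_{\Gamma_0}=0 .
\end{equation}
We call a solution smooth if $\eta$ and $q$ are $C^\infty$ up to the boundary. We write $D_t=\p_t+u\cdot\na$. For noninteger $s$, $C^s$ denotes the usual H\"older space. We fix $\alpha\in(0,1/2)$, and all constants may depend on $\alpha$, $g$, and $\Omega$. The assumption on the data is
\begin{equation}\label{data}
\|u_0\|_{C^{1,\alpha}(\Omega)}+\|u_0\cdot n\|_{C^{3/2+\alpha}(\Gamma_1)+H^{2+\alpha}(\Gamma_1)}\le K .
\end{equation}

\begin{thm}\label{thm_main}
In case {\rm(S)} or {\rm(D)}, there exist $T,C>0$, depending only on $K$ and $\lambda$, with the following property. Every smooth solution on an interval $[0,T_1]$ whose data obey \eqref{rt} and \eqref{data} satisfies
\begin{equation}\label{bounds}
\|\eta-\id\|_{C^{1,\alpha}}+\|u\|_{C^{1,\alpha}}+\|p\|_{C^{3/2+\alpha}}+\|D_tp\|_{C^{1,\alpha}}+\|\Gamma_1(t)\|_{C^{3/2+\alpha}}\le C
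\end{equation}
and $-\p_np\ge\lambda/2$ on $\Gamma_1(t)$, for $0\le t\le\min(T,T_1)$.
\end{thm}

\begin{thm}\label{thm_exist}
In case {\rm(D)}, let $u_0$ be divergence-free and satisfy \eqref{rt} and \eqref{data}. There exist $T,C>0$, depending only on $K$ and $\lambda$, and a solution on $[0,T]$ that satisfies \eqref{bounds} and $-\p_np\ge\lambda/4$ on $\Gamma_1(t)$. It is unique among the solutions for which the left side of \eqref{bounds} is bounded and $-\p_np$ has a positive lower bound. For each $\alpha'\in(0,\alpha)$, the map $u_0\mapsto(\eta,v,q)$ is continuous from this set of data, with the $C^{1,\alpha'}$ topology, into $C([0,T];C^{1,\alpha'})$.
\end{thm}

\begin{thm}\label{thm_sharp}
In case {\rm(S)} with $g>0$, let $0\le\gamma<1/2$ and $1<s<3/2+\gamma$. There exist $\varepsilon>0$ and smooth irrotational data $u_0^N$, which satisfy \eqref{rt} with $\lambda=g/2$ and tend to $0$ in $C^s(\overline\Omega)$ as $N\to\infty$, such that for large $N$ there is no smooth solution on $[0,N^{-\varepsilon}]$ with data $u_0^N$ and $\sup_t\|u\|_{C^{1,\gamma}}\le N^{\varepsilon/2}$.
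\end{thm}

Here $C^{1,0}=C^1$. The choice $\gamma=\alpha$ shows that Theorem~\ref{thm_main} fails if $3/2+\alpha$ in \eqref{data} is replaced by a smaller number. The choice $\gamma=0$ shows that smallness of $u_0$ in $C^s$, with $s<3/2$, does not even give a Lipschitz bound.

\subsection{Norms adapted to the free boundary}
We call $D=\eta(\Omega)$ \emph{admissible} if $\eta(\Gamma_0)=\Gamma_0$ and $\|\eta-\id\|_{C^{1,\alpha}}\le\varepsilon_0$, where $\varepsilon_0$ is a small constant depending on $\Omega$. All estimates below are uniform over admissible domains. When working at a fixed time we write $\Gamma_1$ for the free boundary of $D$, and $d(x)$ for the distance from $x$ to it. We fix a small $r_0>0$ such that, for $z\in\Gamma_1$ and $0<\tau\le8r_0$, the point $z-\tau n(z)$ lies in $D$ at distance at least $\tau/2$ from $\p D$. We set $\|f\|_*=\|f\|_{L^2(\{d>r_0\})}$.

For $x\in D$ let
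\[
B_x=D\cap B\bigl(x,\tfrac12d(x)\bigr),\qquad Q_x=\bigl\{y\in D:\ |y-x|<\sqrt{d(x)},\ \tfrac12d(x)<d(y)<2d(x)\bigr\},
\]
and $f^\sharp(x)=(\fint_{B_x}|f|^2)^{1/2}$. Note that $|Q_x|\approx d(x)^2$. For $\sigma\in\RR$ we define
\begin{gather*}
\|f\|_{\cP^\sigma}=\sup_x d(x)^\sigma f^\sharp(x),\qquad \|f\|_{\cA^\sigma}=\sup_xd(x)^{\sigma-1}\|f\|_{L^2(Q_x)},\\
\|f\|_{\cS^\sigma}=\sup_xd(x)^\sigma\bigl(\|f\|_{L^\infty(B_x)}+d(x)^\alpha[f]_{C^\alpha(B_x)}\bigr).
\end{gather*}
Thus $f\in\cP^\sigma$ has size $d^{-\sigma}$ on each ball $B_x$, while $f\in\cA^\sigma$ has this size only on average over each box $Q_x$. Each scale increases with $\sigma$, and
\begin{equation}\label{embed}
\cS^\sigma\subset\cP^\sigma\subset\cA^\sigma\subset\cP^{\sigma+1/2},\qquad \cS^\tau\cdot\cS^\sigma\subset\cS^{\sigma+\tau}.
\end{equation}
Multiplication by a function that is $O(d^{-\tau})$ maps $\cP^\sigma$ to $\cP^{\sigma+\tau}$ and $\cA^\sigma$ to $\cA^{\sigma+\tau}$.

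Covering arguments show that changing the numerical constants in $B_x$ and $Q_x$ gives equivalent norms. In particular, the norms of $f$ on $D$ and of $f\circ\eta$ on $\Omega$ are equivalent. By Fubini's theorem, the $\cP^\sigma$ and $\cA^\sigma$ norms of $f$ are also equivalent to those of $f^\sharp$, even if $B_x$ is shrunk by a fixed factor.

Let $f_\delta=f1_{\{\delta\le d<2\delta\}}$ for dyadic $\delta$. If $\delta\le s\le r$, the set $B(x,r)\cap\{\delta\le d<2\delta\}$ has measure $O(r^2\delta)$ and is covered by $O(r^2/s^2)$ balls of radius $s$. Hence
\begin{equation}\label{slice}
\|f_\delta\|_{L^2(B(x,r))}\lec r\delta^{1/2-\sigma},\qquad\|f_\delta\|_{L^1(B(x,r))}\lec r^2\delta^{1-\sigma},
\end{equation}
provided that either $\|f\|_{\cP^\sigma}\le1$ and $r\gtrsim\delta$, or $\|f\|_{\cA^\sigma}\le1$ and $r\gtrsim\sqrt\delta$.

The nonlocal estimates in these norms all reduce to the operator
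\[
\cT f(x)=\int_D\frac{|f(y)|}{(|x-y|+d(x))^3}\d y .
\]
We call $(Z,Z')$ a \emph{good pair} in each of the following cases:
\[
Z=Z'=\cP^\sigma,\ 0<\sigma<1;\qquad Z=Z'=\cA^\sigma,\ \tfrac12<\sigma<1;\qquad Z=\cA^\sigma,\ Z'=\cA^{1/2},\ \sigma<\tfrac12 .
\]

\begin{lemma}\label{lem_T}
For every good pair, $\|\cT f\|_{Z'}\lec\|f\|_Z$.
\end{lemma}
\begin{proof}
Let $\|f\|_Z=1$. If $d(x)\approx\rho$ and $d(y)\approx\delta$, the kernel is comparable to $(|x-y|+\rho+\delta)^{-3}$. For $Z=\cP^\sigma$, summing \eqref{slice} over dyadic $r\ge\rho+\delta$ gives $\cT f_\delta(x)\lec\delta^{1-\sigma}/(\rho+\delta)$. The sum over $\delta$ is $O(\rho^{-\sigma})$.

Now let $Z=\cA^\sigma$, $d(x_0)=\rho$, and $R=\sqrt{\rho+\delta}$. Split $f_\delta$ into its parts inside and outside $B(x_0,4R)$. The kernel has integral $O(\delta/(\rho+\delta))$ over $\{d(y)\approx\delta\}$, and $O(\rho/(\rho+\delta))$ over $\{d(x)\approx\rho\}$. By Schur's test and \eqref{slice}, the inner part contributes to $\|\cT f_\delta\|_{L^2(Q_{x_0})}$ at most a constant times
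\[
\frac{\sqrt{\rho\delta}}{\rho+\delta}\,R\,\delta^{1/2-\sigma}=\frac{\rho^{1/2}\delta^{1-\sigma}}{(\rho+\delta)^{1/2}} .
\]
By \eqref{slice}, the outer part contributes $O(\delta^{1-\sigma}/R)$ pointwise on $Q_{x_0}$. This is $O(\rho\delta^{1-\sigma}/R)$ in $L^2(Q_{x_0})$, which obeys the same bound. The sum over dyadic $\delta\lec1$ is $O(\rho^{1-\sigma})$ if $1/2<\sigma<1$, and $O(\rho^{1/2})$ if $\sigma<1/2$.
\end{proof}

\subsection{Properties of the material derivatives}
For a smooth solution set
\[
X_1=u,\qquad X_2=D_tu+ge_3=-\na p,\qquad X_{j+1}=D_tX_j\quad(j\ge2).
\]
Let $M_j=\na X_j$, with the convention $M_jY=Y\cdot\na X_j$, and let $p_j=D_t^jp$ for $j\ge1$. Then $p_j=0$ on $\Gamma_1(t)$. On $\Gamma_0$ we have $X_2\cdot e_3=g$, and $X_j\cdot e_3=0$ for $j\ne2$. Moreover,
\begin{equation}\label{DtM}
\p_t^j\na\eta=(M_j\circ\eta)\na\eta,\qquad D_tM_j=M_{j+1}-M_jM_1 .
\end{equation}
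Differentiating the first equation of \eqref{lagr} $j$ times in $t$ gives
\begin{equation}\label{Xj}
X_{j+2}+\sum_{i=1}^j\binom ji M_i^TX_{j+2-i}=-\na p_j .
\end{equation}

We abbreviate $\dc X=(\div X,\curl X)$, and we omit numerical coefficients and components in sums of products. Differentiating the identity $\det\na\eta=1$ in time, and also the symmetric matrix $(\na\eta)^T\p_t^2\na\eta$, we find
\begin{equation}\label{dcX}
\dc X_j=\sum_{i+k=j}M_iM_k+\sum_{i+k+l=j}M_iM_kM_l\qquad(j\ge2),
\end{equation}
where all indices are at least $1$.

The terms in $\div X_j$ are polarizations of the quadratic and cubic parts of $\det(I+M)$. They are therefore multiples of
\[
\div(X\div Y-X\cdot\na Y)\qquad\text{and}\qquad\p_m\bigl(\epsilon_{ikl}\epsilon_{mrs}X^i\p_rY^k\p_s\tilde Y^l\bigr),
\]
where $X,Y,\tilde Y$ are among $X_1$, $X_2-ge_3$, $X_3,\dots$. Since these fields are tangent to $\Gamma_0$, so are the two fields under the divergence. By symmetry we may take $X$ to be the factor of highest index. Hence, for $j\ge3$, there is a field
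\begin{equation}\label{Vj}
V_j=\sum_{i+k=j,\ i\ge k}X_iM_k+\sum_{i+k+l=j,\ i\ge k,l}X_iM_kM_l ,
\end{equation}
with $X_2$ understood as $X_2-ge_3$, such that $X_j-V_j$ is divergence-free and tangent to $\Gamma_0$. By \eqref{Xj}, for $j\ge1$,
\begin{equation}\label{Gj}
\div(\na p_j+G_j)=0,\qquad(\na p_j+G_j)\cdot e_3|_{\Gamma_0}=0,\qquad G_j:=V_{j+2}+\sum_{i=1}^j\binom jiM_i^TX_{j+2-i}.
\end{equation}

Finally, we define
\begin{equation}\label{Rj}
R_j=X_{j+2}+X_2\cdot\na X_j .
\end{equation}
For $j\ge2$ this says that $D_t^2X_j-\na p\cdot\na X_j=R_j$, which is the wave equation mentioned in the introduction. By \eqref{DtM},
\begin{equation}\label{DtR}
D_tR_j=R_{j+1}+M_j(X_3-M_1X_2).
\end{equation}

\section{Proof of the main result}\label{sec_proof}
For surface waves, each material derivative costs half a power of $d$. This suggests the increasing sequence of spaces
\[
Z_2=\cP^{1/2-\alpha},\qquad Z_3=\cP^{1-\alpha},\qquad Z_4=\cA^{1-\alpha},\qquad Z_5=\cA^{3/2-\alpha},
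\]
and the control quantity
\begin{equation}\label{H}
H(t)=1+\|v\|_{C^{1,\alpha}}+\sum_{j=2}^5\|M_j\|_{Z_j}+\sum_{j=2}^6\|X_j\|_{Z_4}.
\end{equation}
In \eqref{H} the norms are taken on $\Omega$, after composition with $\eta$, so that $H$ is continuous in $t$. Elsewhere we use the equivalent norms on $\Omega(t)$.

The plan is as follows. After the elliptic estimates of Sections~\ref{sec_divcurl}--\ref{sec_pressure}, we show in Section~\ref{sec_static} that $\dc X_j$ and $R_j$ lie in $Z_{j-1}$, one step better than $M_j$. Section~\ref{sec_initial} bounds $H(0)$ by the data. In Section~\ref{sec_energy} an energy estimate for \eqref{Rj} with $j=5$ controls $X_6$ and $M_5$. The remaining terms of \eqref{H} are recovered from these two in Section~\ref{sec_final}.

\subsection{Div-curl estimates}\label{sec_divcurl}
Let $X$ be a smooth vector field on an admissible domain, with $X\cdot e_3$ constant on $\Gamma_0$. Recall that $\Delta X=\na\div X-\curl\curl X$. On $\Gamma_0$, the third component of $X$ satisfies a Dirichlet condition, and the other two satisfy Neumann conditions with data given by $\curl X$. The local Schauder estimates on balls, and on half balls at $\Gamma_0$, therefore give
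\begin{equation}\label{schauder_loc}
\|\na X\|_{\cS^\sigma}\lec\|\dc X\|_{\cS^\sigma}+\|\na X\|_{\cP^\sigma}.
\end{equation}
If $X\cdot e_3=0$ on $\Gamma_0$, then Caccioppoli's inequality gives, for $Z=\cP^\sigma$ or $Z=\cA^\sigma$,
\begin{equation}\label{cacc}
\|\na X\|_Z\lec\|\dc X\|_Z+\|d^{-1}\osc X\|_Z+\|X\|_*,\qquad\osc X:=\inf_{c\in\RR^3}(X-c)^\sharp .
\end{equation}

The next lemma recovers the full gradient from a transversal derivative. It is a variant of a classical argument for Poisson integrals \cite[Chapter~V]{St}.

\begin{lemma}\label{lem_normal}
Let $(Z,Z')$ be a good pair, and let $X,Y$ be smooth vector fields. Then
\begin{align}
\|X\|_{Z'}&\lec\|d\,\na X\|_Z+\|X\|_*,\label{hardy}\\
\|X\|_{C^\alpha(\Gamma_1)}&\lec\|\na X\|_{\cP^{1-\alpha}}+\|X\|_* .\label{trace}
\end{align}
If $b\in C^\gamma(\overline D)$, $0<\gamma<1$, is a vector field with $b=|b|n$ and $|b|\ge\lambda/2$ on $\Gamma_1$, then
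\begin{equation}\label{normal}
\|\na X\|_{Z'}\lec_\lambda\|\dc X\|_Z+\|b\cdot\na X+Y\|_Z+\|d\,\na Y\|_Z+[b]_{C^\gamma}\|d^\gamma\na X\|_Z+\|\na X\|_* .
\end{equation}
\end{lemma}
\begin{proof}
We need only consider points $x$ with $d(x)\le2r_0$. Let $z\in\Gamma_1$ be a nearest point to $x$. Put $e=-n(z)$, and let $x_\tau=z+\tau e$ and $B^\tau=B(x_\tau,\tau/8)$ for $d(x)\le\tau\le4r_0$. On $B^\tau$ we have $d\approx\tau$, and by Fubini's theorem
\begin{equation}\label{cone}
\int_{d(x)}^{4r_0}\Bigl(\fint_{B^\tau}|f|\Bigr)\frac{\d\tau}\tau\lec\cT f(x).
\end{equation}
Let $\varphi\in C_c^\infty(B(0,1))$ be radial with integral $1$. Write $\varphi_s=s^{-3}\varphi(\cdot/s)$ and take $s=\tau/16$.

The $\tau$-derivative of $(X*\varphi_s)(x_\tau)$ is $O(\fint_{B^\tau}|\na X|)$. Together with \eqref{cone}, Poincar\'e's inequality near $x$, and Lemma~\ref{lem_T}, this proves \eqref{hardy}. The same bound, integrated from $\tau=0$, gives $|X(z)-(X*\varphi_s)(x_\tau)|\lec\tau^\alpha\|\na X\|_{\cP^{1-\alpha}}$. The averages attached to two nearby points $z,z'$, with $\tau\approx|z-z'|$, differ by at most the same amount. This proves \eqref{trace}.

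For \eqref{normal}, fix $|y|<d(x)/16$ and let $\mu(\tau)=(\na X*\varphi_s)(x_\tau+y)$. Since $\varphi$ is radial, $\xi\varphi(\xi)=\na\psi(\xi)$ for some $\psi\in C_c^\infty(B(0,1))$. Thus $\p_s\varphi_s=-s\Delta\psi_s$, and
\[
\mu'(\tau)=\Bigl(\na(e\cdot\na X)*\varphi_s-\tfrac s{16}\,\na\Delta X*\psi_s\Bigr)(x_\tau+y).
\]
In the first term we substitute
\[
-|b(z)|\,e\cdot\na X=(b\cdot\na X+Y)+(b(z)-b)\cdot\na X-Y ,
\]
and in the second we express $\Delta X$ through $\dc X$. We move the outer derivatives onto the kernels, except in the term containing $Y$ alone. This gives
\[
|\mu'(\tau)|\lec_\lambda\frac1\tau\fint_{B^\tau}f,\qquad f:=|\dc X|+|b\cdot\na X+Y|+d|\na Y|+[b]_{C^\gamma}d^\gamma|\na X| .
\]
By \eqref{cone}, $|\mu(d(x))|\lec_\lambda\cT f(x)+\|\na X\|_*$.

It remains to remove the mollifier, with $s=d(x)/16$. By Newton's theorem, the Dirac mass minus $\varphi_s$ equals $\Delta\Psi$ for a function $\Psi$ supported in $\overline{B(0,s)}$. Hence $\na X-\na X*\varphi_s$ is a combination of the convolutions $\na^2\Psi*\dc X$. Their multipliers $\xi_i\xi_k|\xi|^{-2}(1-\hat\varphi(s\xi))$ are uniformly bounded, so
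\[
\Bigl(\fint_{B(x,d(x)/16)}|\na X|^2\Bigr)^{1/2}\lec_\lambda(\dc X)^\sharp(x)+\cT f(x)+\|\na X\|_* .
\]
Lemma~\ref{lem_T} now gives \eqref{normal}.
\end{proof}

We also need a global Schauder estimate. We write $n\cdot\na_{\tan}X$ for the tangential part of $(\na X)^Tn$.

\begin{lemma}\label{lem_schauder}
If $X$ is a smooth vector field on an admissible domain $D$, then
\[
\|X\|_{C^{1,\alpha}}\lec\|\dc X\|_{C^\alpha}+\|n\cdot\na_{\tan}X\|_{C^\alpha(\p D)}+\|X\|_{L^\infty}.
\]
\end{lemma}
\begin{proof}
Each component solves $\Delta X^i=\div f_i$, with $f_i$ linear in $\dc X$. Denote the right side of the claimed inequality by $J$. For small $r$ let
\[
J_r=J+r^\alpha[\na X]_{C^\alpha}+r^{-\alpha}\|\na X\|_{L^\infty}.
\]
Fix $z\in\p D$ and rotate so that $n(z)=e_3$. On $\p D\cap B(z,4r)$ we have $|n-e_3|\lec r^\alpha$, so the tangential gradient of $X^3$ has $C^\alpha$ seminorm $O(J_r)$ there. The Schauder estimate for the Dirichlet problem gives $[\na X^3]_{C^\alpha(D\cap B(z,2r))}\lec J_r$. For $i=1,2$,
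\[
\p_nX^i=\p_iX^3+(\p_3X^i-\p_iX^3)+(n-e_3)\cdot\na X^i ,
\]
and the estimate for the Neumann problem gives $[\na X^i]_{C^\alpha(D\cap B(z,r))}\lec J_r$. Adding the interior estimate, we obtain $[\na X]_{C^\alpha}\lec J_r$. We fix $r$ small to absorb the second term of $J_r$, and remove the third by interpolation.
\end{proof}

\subsection{Pressure estimate}\label{sec_pressure}

\begin{lemma}\label{lem_dir}
Let $(Z,Z)$ be a good pair. If $\phi=0$ on $\Gamma_1$, and $\na\phi+G$ is divergence-free and tangent to $\Gamma_0$, then $\|\na\phi\|_Z\lec\|G\|_Z$.
\end{lemma}
\begin{proof}
In case (S) we reflect across $\Gamma_0$, taking $\phi$, $G^1$, $G^2$ even and $G^3$ odd. In both cases we then have $-\Delta\phi=\div G$ weakly in a $C^{1,\alpha}$ domain, with $\phi=0$ on the whole boundary. The Green's function satisfies $|\na_x\na_y\cG(x,y)|\lec|x-y|^{-3}$. This follows from $0\le\cG\lec|x-y|^{-1}$ by applying, in each variable, the interior and boundary gradient estimates for harmonic functions; see \cite{Wi}.

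Fix $x$, and split $G$ into its parts inside and outside $B(x,d(x)/2)$. Using the energy inequality for the first part and the kernel bound for the second, we get
\[
\Bigl(\fint_{B(x,d(x)/4)}|\na\phi|^2\Bigr)^{1/2}\lec G^\sharp(x)+\cT G(x).
\]
The claim follows from Lemma~\ref{lem_T}.
\end{proof}

We apply this to $p_j$ for $j=3,4,5$. The term $M_j^TX_2$ in $G_j$ is too large, but its main part is a curl. In case (S), let $\theta(x_3)$ be a cutoff equal to $1$ near $\Gamma_0$ and supported in $\{d>r_0\}$. In case (D), let $\theta=0$. Put $\tilde X_2=X_2-g\theta e_3$. Both $X_j$ and $\tilde X_2$ are tangent to $\Gamma_0$, and hence so is $\curl(X_j\times\tilde X_2)$. We may therefore subtract this field from $G_j$ in \eqref{Gj}. We have
\begin{align*}
M_j^TX_2-\curl(X_j\times\tilde X_2)={}&(M_j^T-M_j)X_2+\tilde X_2\div X_j+g\theta M_je_3\\
&+X_j\cdot\na\tilde X_2-X_j\div\tilde X_2 .
\end{align*}
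Consequently, $|G_j-\curl(X_j\times\tilde X_2)|\lec F_j$, where
\begin{align*}
F_j={}&\sum_{i=3}^{j+1}|X_i||M_{j+2-i}|+\sum_{\substack{i+k+l=j+2\\ i\ge k,l}}(1+|X_i|)|M_k||M_l|\\
&+(1+|X_2|)|\dc X_j|+1_{\{d>r_0\}}(|M_j|+|X_j|).
\end{align*}
By \eqref{Xj} we also have $|R_j+\na p_j|\lec F_j$. Lemma~\ref{lem_dir} applies to $Z_2$, $Z_3$, and $Z_4$, and it yields
\begin{equation}\label{Rest}
\|R_j\|_{Z_{j-1}}\lec\|F_j\|_{Z_{j-1}},\qquad j=3,4,5 .
\end{equation}

\subsection{Estimates at a fixed time}\label{sec_static}
From now on, $P$ denotes a constant depending only on $\lambda$ and on an upper bound $\Lambda$ for $H$.

\begin{lemma}\label{lem_static}
Suppose that $\Omega(t)$ is admissible and $H(t)\le\Lambda$. Then
\begin{equation}\label{pointwise}
\begin{gathered}
|M_2|+|X_4|\le Pd^{\alpha-1/2},\qquad|M_3|\le Pd^{\alpha-1},\\
\|X_2\|_{C^{1/2+\alpha}}+\|X_3\|_{C^\alpha}+\|p_1\|_{C^{1,\alpha}}\le P .
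\end{gathered}
\end{equation}
If also $-\p_np\ge\lambda/2$ on $\Gamma_1(t)$, then
\begin{equation}\label{gain}
\sum_{j=3}^6\|\dc X_j\|_{Z_{j-1}}+\sum_{j=3}^5\|R_j\|_{Z_{j-1}}+\|M_6\|_{\cA^2}+\|X_7\|_{\cA^2}\le P .
\end{equation}
\end{lemma}
\begin{proof}
In this proof, membership in a space means that the norm is at most $P$. We have $M_1\in\cS^0$ and $M_4\in Z_4\subset\cP^{3/2-\alpha}$. Using \eqref{dcX}, \eqref{embed}, and \eqref{schauder_loc} for $j=2,3,4$ in turn, we obtain
\[
M_2\in\cS^{1/2-\alpha},\qquad M_3\in\cS^{1-\alpha},\qquad M_4\in\cS^{3/2-\alpha}.
\]
Integrating these bounds from the interior, where $\|X_j\|_*\lec\Lambda$, gives the claims on $X_2$, $X_3$, and $X_4$. The bound on $p_1$ follows from $\na p_1=-X_3-M_1^TX_2$. This proves \eqref{pointwise}.

In particular $M_1$, $X_2$, and $X_3$ are bounded. We disregard such factors below, as well as the last term of $F_j$, which lies in each of the spaces $Z_i$. The remaining terms in $\dc X_3$ and $F_3$ are $1$, $M_2$, and $X_4$. They belong to $Z_2$, and so $R_3\in Z_2$ by \eqref{Rest}.

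Next we claim that
\begin{equation}\label{half}
X_5,\ M_3\in Z_3\cap\cA^{1/2}.
\end{equation}
Indeed, $dM_5\in\cA^{1/2-\alpha}\subset Z_3$, so \eqref{hardy} gives the claim for $X_5$. For $M_3$ we apply \eqref{normal} with $X=X_3$, $Y=X_5$, $b=X_2$, $\gamma=1/2$, and the good pair $(\cA^{1/2-\alpha},\cA^{1/2})$. The functions $\dc X_3$, $R_3$, $dM_5$, and $d^{1/2}M_3$ all lie in $\cA^{1/2-\alpha}$, and \eqref{half} follows.

The terms that appear for the first time at each of the next levels are as follows.
\begin{center}
\begin{tabular}{lll}
expression & new terms & space\\ \hline
$\dc X_4$, $F_4$ & $X_5$, \ $M_3$, \ $X_4M_2$, \ $M_2M_2$ & $Z_3=\cP^{1-\alpha}$\\
$\dc X_5$, $F_5$ & $X_6$, \ $M_4$, \ $X_5M_2$, \ $X_4M_3$, \ $M_2M_3$ & $Z_4=\cA^{1-\alpha}$\\
$\dc X_6$ & $M_5$, \ $M_2M_4$, \ $M_3M_3$, \ $M_2M_2M_2$ & $Z_5=\cA^{3/2-\alpha}$
\end{tabular}
\end{center}
The single factors lie in the indicated spaces by \eqref{H} and \eqref{half}. The products in the first row are $O(d^{2\alpha-1})$. Each product in the second row has one factor in $\cA^{1/2}$ and one that is $O(d^{\alpha-1/2})$. In the third row, $M_2M_4\in\cA^{3/2-2\alpha}$, $M_3M_3\in d^{\alpha-1}\cA^{1/2}$, and $|M_2|^3\le Pd^{3\alpha-3/2}$. With \eqref{Rest}, this bounds the two sums in \eqref{gain}. Finally, $M_6\in\cA^{2-\alpha}$ by \eqref{cacc}, and $X_7=R_5-M_5X_2\in Z_5$.
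\end{proof}

\subsection{Estimates at the initial time}\label{sec_initial}

\begin{lemma}\label{lem_initial}
If \eqref{data} holds, then $H(0)$ is bounded by a constant depending only on $K$.
\end{lemma}
\begin{proof}
Here $t=0$, the domain is smooth, and all bounds depend only on $K$.

\emph{Step 1.} Let $U=\na\psi$, where $\psi$ is harmonic, $\p_n\psi=u_0\cdot n$ on $\Gamma_1$, and $\p_3\psi=0$ on $\Gamma_0$. By \eqref{data} and elliptic regularity, $U=U'+U''$ with harmonic fields $U'\in C^{3/2+\alpha}$ and $U''\in H^{5/2+\alpha}$. They are smooth up to $\Gamma_0$ by reflection. Interior estimates for harmonic functions give $|\na^3U'|\lec d^{\alpha-3/2}$. On a ball $B$ with $\operatorname{diam}B\approx d\approx\rho$ they also give
\[
\|\na^3U''\|_{L^2(B)}\lec\rho^{\alpha-1/2}[\na^2U'']_{H^{1/2+\alpha}(2B)},
\]
where the bracket is the Gagliardo seminorm. Summing the squares over such balls, we get $\|\na^3U''\|_{L^2(\{d\approx\rho\})}\lec\rho^{\alpha-1/2}$. Therefore
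\begin{equation}\label{U}
U\in C^{1,\alpha},\qquad|\na^2U|\lec d^{\alpha-1},\qquad\na^3U\in Z_5 .
\end{equation}

\emph{Step 2.} Since $\Delta p=-\operatorname{tr}M_1^2\in C^\alpha$, with $p=0$ on $\Gamma_1$ and $\p_3p=-g$ on $\Gamma_0$, we have $X_2\in C^{1,\alpha}$. Then $G_1\in C^\alpha$, and the Schauder estimate for \eqref{Gj} gives $p_1\in C^{1,\alpha}$. By \eqref{Xj}, $X_3\in C^\alpha$. Repeating this with $G_2\in C^\alpha$ gives $X_4\in C^\alpha$.

\emph{Step 3.} Let $\tilde X=X_3+X_2\cdot\na U$. Since $\dc U=0$, we have $\dc\tilde X\in C^\alpha$ by \eqref{dcX}. If $\tau$ is tangent to $\Gamma_1$, then \eqref{Xj} with $j=1$ gives
\begin{equation}\label{tangential}
X_3\cdot\tau=-X_2\cdot\p_\tau u\qquad\text{on }\Gamma_1 .
\end{equation}
The matrix $\na U$ is symmetric, $X_2$ is normal to $\Gamma_1$, and $(u-U)\cdot n=0$ there. Hence
\[
\tilde X\cdot\tau=-X_2\cdot\p_\tau(u-U)=(X_2\cdot n)\,(u-U)\cdot\p_\tau n ,
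\]
and so $\tilde X\times n\in C^{1,\alpha}(\Gamma_1)$. On $\Gamma_0$, the component $\tilde X\cdot e_3=g\p_3U^3$ is smooth. We now use the classical estimate for the div-curl system in a smooth domain (see \cite{BvW}; it is local near each boundary component),
\[
\|\tilde X\|_{C^{1,\alpha}}\lec\|\dc\tilde X\|_{C^\alpha}+\|\tilde X\times n\|_{C^{1,\alpha}(\Gamma_1)}+\|\tilde X\cdot e_3\|_{C^{1,\alpha}(\Gamma_0)}+\|\tilde X\|_{L^\infty}.
\]
It gives
\begin{equation}\label{M3}
M_3=-X_2\cdot\na(\na U)+O(1),\qquad\text{and in particular}\qquad|M_3|\lec d^{\alpha-1}.
\end{equation}

\emph{Step 4.} By \eqref{dcX} and \eqref{M3}, $\dc X_4\in Z_3$. Since $\osc X_4\lec d^\alpha$, \eqref{cacc} gives $M_4\in Z_3$. We also have $F_3\in Z_2$, and so $R_3\in Z_2$ by \eqref{Rest}. By \eqref{Rj} and \eqref{M3},
\[
X_5-Y\in Z_2,\qquad\text{where }Y=(X_2\otimes X_2):\na^2U .
\]
By \eqref{U}, $Y\in Z_3$ and $\na Y\in Z_5$. Thus $X_5\in Z_3$, and
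\[
d^{-1}\osc X_5\lec(\na Y)^\sharp+d^{-1}(X_5-Y)^\sharp\in Z_5 .
\]
Since $M_2$ is bounded, $\dc X_5\in Z_3$, and \eqref{cacc} gives $M_5\in Z_5$. Finally $F_4\in Z_3$, so $R_4\in Z_3$ and $X_6=R_4-M_4X_2\in Z_3\subset Z_4$. This bounds every term in \eqref{H}.
\end{proof}

\subsection{Weighted energy estimate}\label{sec_energy}
In the rest of Section~\ref{sec_proof} we assume that $H\le\Lambda$ on $[0,T]$. We denote by $C_0$ constants that depend only on $K$ and $\lambda$, and \emph{not} on $\Lambda$. We take $T$ so small, depending on $\Lambda$, $K$, and $\lambda$, that each of the finitely many products $TP$ below is as small as needed. In particular $\|\eta-\id\|_{C^{1,\alpha}}\le T\Lambda\le\varepsilon_0$, so $\Omega(t)$ is admissible.

We first record the bounds that follow from integration along particle paths.

\begin{lemma}\label{lem_stab}
On $[0,T]$ we have $-\p_np\ge\lambda/2$ on $\Gamma_1(t)$, and
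\begin{gather}
\|u\|_{L^\infty}+\|\curl u\|_{C^\alpha}+\|X_2\|_{C^\alpha}+\sum_{j=2}^5\bigl(\|X_j\|_{Z_4}+\|M_j\|_{\cA^2}\bigr)+\|X_6\|_{\cA^2}\le C_0,\label{low1}\\
\|\dc X_j\|_{Z_j}+\|R_j\|_{Z_j}\le C_0,\qquad j=2,3,4 .\label{low2}
\end{gather}
\end{lemma}
\begin{proof}
For each of these norms, $\|f(t)\|\lec\|f(0)\|+\int_0^t\|D_tf\|\d t'$. The initial norms are at most $C_0$ by Lemmas~\ref{lem_static} and~\ref{lem_initial}. By \eqref{pointwise}, $X_2\circ\eta$ changes by at most $TP$ in $C^\alpha$. Since $X_2=-(\p_np)n$ on $\Gamma_1(t)$, this proves the first claim, and so \eqref{gain} holds on $[0,T]$.

For \eqref{low1} we use $D_t\curl u=M_1\curl u$, the definition of $X_j$, and \eqref{DtM}. For \eqref{low2} we use \eqref{DtR} and $D_t\dc X_j=\dc X_{j+1}+M_jM_1$. In each case the norm of the material derivative is at most $P$, by \eqref{H}, \eqref{pointwise}, and \eqref{gain}.
\end{proof}

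\begin{lemma}\label{lem_energy}
On $[0,T]$ we have $\|X_6\|_{Z_4}+\|M_5\|_{Z_5}\le C_0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem_stab}, $C_0^{-1}d\le p\le C_0d$ in a layer along $\Gamma_1(t)$ of width $C_0^{-1}$. Choose a smooth cutoff $\chi$ with $D_t\chi=0$ and $|\na\chi|\le C_0$, which is supported in this layer and equals $1$ in a thinner layer of comparable width. Fix a point $z$ on the initial free boundary, and let $\zeta=|\eta^{-1}(x,t)-z|^2$. Then $D_t\zeta=0$ and $|\na\zeta|\lec\zeta^{1/2}$.

Let $\kappa$ be smooth and nondecreasing, with $\kappa=0$ on $(-\infty,1/2]$, $\kappa'>0$ on $[1,2]$, and $\kappa=1$ on $[3,\infty)$. Let $m$ be smooth and nonincreasing, with $m=1$ on $[0,1]$ and $m=0$ on $[2,\infty)$. For small $\rho>0$ define
\[
W=\rho\,\chi\,\kappa\Bigl(\frac p\rho\Bigr)m\Bigl(\frac\zeta p\Bigr),\qquad
w=\chi\,\kappa'\Bigl(\frac p\rho\Bigr)m\Bigl(\frac\zeta p\Bigr)-\rho\,\chi\,\kappa\Bigl(\frac p\rho\Bigr)m'\Bigl(\frac\zeta p\Bigr)\frac\zeta{p^2}.
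\]
Thus $w\ge0$ is the derivative of $W$ with respect to $p$. Both weights are supported in the set
\[
S=\{p\ge\rho/2,\ \zeta\le2p\}\cap\operatorname{supp}\chi ,
\]
which does not meet $\p\Omega(t)$. Since $|D_tp|\le Pd$ by \eqref{pointwise}, we have on $S$
\begin{equation}\label{weights}
\begin{gathered}
W\le\rho,\qquad w+|\na W|\le\frac{C_0\rho}d,\qquad|\na W-w\na p|\le\frac{C_0\rho}{d^{1/2}},\\
|D_tW|\le P\rho,\qquad|D_tw|\le\frac{P\rho}d .
\end{gathered}
\end{equation}
The part of $S$ on which $d\approx\delta$ is empty unless $\delta\ge\rho/C_0$, and it lies in a ball of radius $C_0\sqrt\delta$. Since $\alpha<1/2$, \eqref{slice} gives
\begin{equation}\label{sum}
\rho\int_S|f|^2\le C_0\,\rho\sum_{\delta\ge\rho/C_0}\delta^{2\alpha-1}\|f\|_{Z_5}^2\le C_0\,\rho^{2\alpha}\|f\|_{Z_5}^2 .
\end{equation}

Consider the energy
\[
E(t)=\frac12\int_{\Omega(t)}\bigl(w|X_6|^2+W|M_5|^2\bigr).
\]
By \eqref{weights}, \eqref{sum}, and Lemma~\ref{lem_initial}, $E(0)\le C_0\rho^{2\alpha}$. Since $D_tX_6=M_5\na p+R_5$ and $D_tM_5=M_6-M_5M_1$,
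\begin{align*}
E'={}&\int\bigl((M_5\na W)\cdot X_6+WM_5:M_6\bigr)+\int\bigl(M_5(w\na p-\na W)\bigr)\cdot X_6+\int wR_5\cdot X_6\\
&-\int WM_5:(M_5M_1)+\frac12\int\bigl(|X_6|^2D_tw+|M_5|^2D_tW\bigr).
\end{align*}
The first integral is the only one of top order. Since $WX_6$ has compact support, it equals
\[
\int\na X_5:\na(WX_6)=\int\div X_5\,\div(WX_6)+\int\curl X_5\cdot\curl(WX_6).
\]
It is therefore bounded by
\[
C_0\,\rho\int_S|\dc X_5|\bigl(d^{-1}|X_6|+|\dc X_6|\bigr).
\]
Estimating the other integrals directly by \eqref{weights}, we obtain
\[
|E'|\le P\rho\int_Sf^2,\qquad f:=|M_5|+|\dc X_6|+d^{-1/2}\bigl(|X_6|+|R_5|+|\dc X_5|\bigr).
\]
By \eqref{H} and \eqref{gain}, $\|f\|_{Z_5}\le P$. Hence \eqref{sum} gives $E(t)\le(C_0+TP)\rho^{2\alpha}\le C_0\rho^{2\alpha}$, uniformly in $z$ and $\rho$.

If $\rho\le C_0^{-1}$, then $w\gtrsim1$ and $W\gtrsim\rho$ on $\{\rho\le p\le2\rho,\ \zeta\le\rho\}\cap\operatorname{supp}\chi$. Every box $Q_x$ with $d(x)\le C_0^{-1}$ is covered by at most $C_0$ such sets, with $\rho$ comparable to $d(x)$. For these boxes we conclude that
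\[
\|X_6\|_{L^2(Q_x)}+d(x)^{1/2}\|M_5\|_{L^2(Q_x)}\le C_0\,d(x)^\alpha .
\]
For the remaining boxes this bound follows from \eqref{low1}.
\end{proof}

\subsection{Final estimates}\label{sec_final}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We keep the assumptions of Section~\ref{sec_energy} and show that $H\le C_0$ on $[0,T]$. Apply \eqref{normal} to $X=X_j$, for $j=4,3,2$, with $b=X_2$, $\gamma=\alpha$, and $Z=Z'=Z_j$. For small $\rho>0$, \eqref{low1} gives
\[
\|d^\alpha M_j\|_{Z_j}\lec\rho^\alpha\|M_j\|_{Z_j}+C(\rho)C_0 .
\]
Since $[X_2]_{C^\alpha}\le C_0$, we can fix $\rho$, depending only on $K$ and $\lambda$, so that the first term is absorbed. We take $Y=0$ for $j=4$, and $Y=X_{j+2}$ for $j=3,2$. Using \eqref{Rj}, \eqref{low1}, \eqref{low2}, and \eqref{embed}, we find
\begin{align*}
\|M_4\|_{Z_4}&\le C_0\bigl(1+\|X_6\|_{Z_4}\bigr),\\
\|M_3\|_{Z_3}&\le C_0\bigl(1+\|dM_5\|_{Z_3}\bigr)\le C_0\bigl(1+\|M_5\|_{Z_5}\bigr),\\
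\|M_2\|_{Z_2}&\le C_0\bigl(1+\|dM_4\|_{Z_2}\bigr)\le C_0\bigl(1+\|M_4\|_{Z_4}\bigr).
\end{align*}
By Lemma~\ref{lem_energy}, all three norms are at most $C_0$.

Now \eqref{trace} gives $\|X_3\|_{C^\alpha(\Gamma_1(t))}\le C_0$. The identity \eqref{tangential}, which is valid at all times, says that $n\cdot\p_\tau u=-X_3\cdot\tau/|X_2|$ on $\Gamma_1(t)$. On $\Gamma_0$ we have $n\cdot\na_{\tan}u=0$. Thus Lemma~\ref{lem_schauder} and \eqref{low1} give $\|u\|_{C^{1,\alpha}}\le C_0$, and hence $\|v\|_{C^{1,\alpha}}\le C_0$. Together with \eqref{low1} and Lemma~\ref{lem_energy}, this shows that $H\le C_0$.

We may assume that this last $C_0$ exceeds $H(0)$. Choose $\Lambda=2C_0$, and then $T$ as in Section~\ref{sec_energy}. Since $H$ is continuous, it cannot reach $\Lambda$ on $[0,\min(T,T_1)]$. The bounds \eqref{bounds} follow from \eqref{H} and \eqref{pointwise}, because $n=X_2/|X_2|$ on $\Gamma_1(t)$. The lower bound on $-\p_np$ is in Lemma~\ref{lem_stab}.
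\end{proof}

\section{Existence and uniqueness}\label{sec_exist}
We use three results of \cite[Theorems~1.3--1.5]{IPTT}. Fix $\epsilon=\alpha/2$ and a sufficiently small $C^{1,\epsilon}$ neighborhood $\mathcal N$ of $\p\Omega$, and set
\[
A=\|u\|_{C^{1/2+\epsilon}}+\|\Gamma_1(t)\|_{C^{1,\epsilon}},\qquad B=\|u\|_{W^{1,\infty}}+\|\Gamma_1(t)\|_{C^{1,1/2}} .
\]
The statements concern data and solutions whose free boundary lies in $\mathcal N$ and for which $-\p_np$ has a positive lower bound.
\begin{itemize}
\item[(i)] If the initial velocity and surface are in $H^s$, $s>5/2$, then there is a solution, continuous in $H^s$, on a time interval that depends only on their norms and on the lower bound.
\item[(ii)] For each integer $k\ge3$ there is an energy $E^k\approx_A\|u\|_{H^k}^2+\|\Gamma_1(t)\|_{H^k}^2$ such that $\frac{\mathrm d}{\mathrm dt}E^k\lec_AB\,E^k\log(2+E^k)$.
\item[(iii)] For given data there is at most one solution with $\sup_tA+\int(B+\|D_tp\|_{W^{1,\infty}})\d t<\infty$.
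\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm_exist}]
Choose smooth fields $\tilde u^\ell\to u_0$ in $C^{1,\epsilon}$ that are bounded in $C^{1,\alpha}$. Choose also smooth functions $f^\ell\to u_0\cdot n$ in $C^{1,\epsilon}(\Gamma_1)$ that have mean zero and are bounded in $C^{3/2+\alpha}+H^{2+\alpha}\subset C^{1,\alpha}$. Both bounds can be taken $O(K)$. Let $u_0^\ell=\tilde u^\ell-\na\psi^\ell$, where
\[
\Delta\psi^\ell=\div\tilde u^\ell,\qquad\p_n\psi^\ell=\tilde u^\ell\cdot n-f^\ell .
\]
The fields $u_0^\ell$ are smooth and divergence-free. By Schauder estimates they converge to $u_0$ in $C^{1,\epsilon}$ and satisfy \eqref{data} with a constant $O(K)$. Their pressures converge in $C^2$, so \eqref{rt} holds with $\lambda/2$ for large $\ell$.

By (i) and (ii), each $u_0^\ell$ generates a smooth solution. Let $T$ be given by Theorem~\ref{thm_main}. Since $\|\eta^\ell-\id\|_{C^{1,\alpha}}\le Ct$, we may decrease $T$ so that the free boundaries stay well inside $\mathcal N$. As long as the solution exists in $[0,T]$, the quantities $A$ and $B$ are bounded and $-\p_np\ge\lambda/4$. By (ii) every $H^k$ norm stays bounded, and by (i) the solution extends smoothly to all of $[0,T]$.

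The functions $\eta^\ell-\id$, $v^\ell$, $q^\ell$, and $q^\ell_t$ are bounded in $C^{1,\alpha}$, and their time derivatives are bounded in $L^\infty$. For $q^\ell_{tt}=p_2\circ\eta^\ell$, this holds because $|\na p_2|\lec d^{\alpha-1/2}$, by \eqref{Xj} and \eqref{pointwise}. Hence a subsequence converges in $C([0,T];C^{1,\alpha'})$ for every $\alpha'<\alpha$. The limit solves \eqref{lagr} with data $u_0$ and inherits the bounds.

Uniqueness follows from (iii). Indeed, a second solution that agrees with ours up to a time $t<T$ remains in $\mathcal N$ slightly beyond $t$, and so agrees with ours there as well. For a convergent sequence of data, the same compactness argument and uniqueness give convergence of the solutions.
\end{proof}

\section{Sharpness of the assumption}\label{sec_sharp}
We use a linear wave that focuses at a point, as in the linear counterexample of \cite{ABZ}. To compare it with the nonlinear solution we use an exact identity for harmonic test functions, in the spirit of \cite{AFM}.

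\begin{proof}[Proof of Theorem~\ref{thm_sharp}]
We take $\TT=\RR/2\pi\mathbb Z$ and write $x=(x',x_3)$. Choose $\varepsilon\in(0,1/4]$ with $s+2\varepsilon<3/2+\gamma$, and set $t_N=N^{-\varepsilon}$ and $a=N^{-1-\gamma+\varepsilon}$. Let $\beta\in C_c^\infty(\{1<|\xi|<2\})$ be real, even, and nonzero. Define
\[
\Phi=aN^{-3}\sum_{k\in\mathbb Z^2}\beta\Bigl(\frac kN\Bigr)\cos\bigl(\sqrt{g|k|}\,(t-t_N)\bigr)e^{ik\cdot x'}\bigl(e^{|k|(x_3-1)}+e^{-|k|(x_3+1)}\bigr),
\]
and let $u_0^N=\na\Phi(\cdot,0)$. The function $\Phi$ is real and harmonic, with $\p_3\Phi=0$ on $\Gamma_0$ and $\Phi_t(\cdot,t_N)=0$. Moreover, $\Phi_{tt}+g\p_3\Phi=O(e^{-N/2})$ for $x_3\ge0$.

The Hessian of $|\xi|^{1/2}$ is nondegenerate. Poisson summation and stationary phase therefore give
\begin{equation}\label{disp}
\Bigl|\sum_k\tilde\beta\Bigl(\frac kN\Bigr)e^{i(k\cdot x'+\tau\sqrt{g|k|})}\Bigr|\lec\frac{N^2}{1+|\tau|N^{1/2}},\qquad|\tau|\le2,
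\end{equation}
uniformly for $\tilde\beta$ in bounded sets of smooth functions supported in $\operatorname{supp}\beta$. Hence, for $j\ge0$, $0\le t\le t_N$, and $0\le x_3\le1+1/N$,
\begin{equation}\label{Phi}
|\na^{j+1}\Phi|\lec\frac{aN^j}{1+(t_N-t)N^{1/2}} .
\end{equation}
In particular $\|u_0^N\|_{C^s}\lec N^{s-3/2-\gamma+2\varepsilon}\to0$. The initial pressure then tends to $g(1-x_3)$ in $C^1$, which gives \eqref{rt}. Writing $\cos^2y=(1+\cos2y)/2$ and using Parseval's identity and \eqref{disp}, we also find
\[
E_0:=\|u_0^N\|_{L^2}^2\approx a^2N^{-3}.
\]

Suppose that a smooth solution exists on $[0,t_N]$ with $\|u\|_{C^{1,\gamma}}\le L:=N^{\varepsilon/2}$. Since $Lt_N\to0$, the surface $\Gamma_1(t)$ is a graph $x_3=h(x',t)$ with $|\na h|\le1$. Conservation of mass and energy gives
\[
\|u\|_{L^2}^2+g\|h-1\|_{L^2}^2=E_0 .
\]
By interpolation with the Lipschitz bound, $\|h-1\|_{L^\infty}\lec E_0^{1/4}\lec N^{-9/8}$. Thus $|h-1|\le\delta:=CN^{-9/8}$, and \eqref{Phi} holds throughout $\Omega(t)$.

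Let $I(t)=\int_{\Omega(t)}(u\cdot\na\Phi-\Phi_t)$. The function $\Phi$ has no zero mode, so $I(0)=E_0$. We have $\int\na p\cdot\na\Phi=0$, by \eqref{bcs} and the properties of $\Phi$. Therefore
\[
I'=\int_{\Omega(t)}D_t(u\cdot\na\Phi-\Phi_t)=\int_{\Omega(t)}(u\otimes u):\na^2\Phi-\int_{\Omega(t)}(\Phi_{tt}+g\p_3\Phi).
\]
By \eqref{Phi},
\[
|I(t_N)-E_0|\lec E_0\,aN^{1/2}\log N+e^{-N/2}=o(E_0).
\]

On the other hand, $I(t_N)=\int u\cdot\na\Phi$. In the layer $|x_3-1|\le\delta$, the $L^2$ norm of $\na\Phi$ is $O((N\delta E_0)^{1/2})$, so this layer contributes $o(E_0)$. Below the layer we integrate first in $x'$. Since $\Phi$ has horizontal frequencies of size $N$, this part is at most
\[
CN^{-1-\gamma}\|u\|_{C^{1,\gamma}}\|\na\Phi(\cdot,t_N)\|_{L^1(\Omega)}\lec LN^{-1-\gamma}\,aN^{-3}.
\]
It follows that $a^2N^{-3}\lec LaN^{-4-\gamma}$, that is, $N^\varepsilon\lec N^{\varepsilon/2}$. This is false for large $N$.
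\end{proof}

\begin{thebibliography}{WZZZ}
\small
\bibitem[AFM]{AFM} M.~J. Ablowitz, A.~S. Fokas, and Z.~H. Musslimani, \emph{On a new non-local formulation of water waves}, J. Fluid Mech. 562 (2006), 313--343.
\bibitem[ABZ]{ABZ} T. Alazard, N. Burq, and C. Zuily, \emph{Cauchy theory for the gravity water waves system with non localized initial data}, arXiv:1305.0457.
\bibitem[AKOT]{AKOT} M.~S. Aydin, I. Kukavica, W.~S. O\.za\'nski, and A. Tuffaha, \emph{Construction of the free-boundary 3D incompressible Euler flow under limited regularity}, arXiv:2307.02201.
\bibitem[BvW]{BvW} J. Bolik and W. von Wahl, \emph{Estimating $\nabla u$ in terms of $\div u$, $\curl u$, either $(\nu,u)$ or $\nu\times u$ and the topology}, Math. Methods Appl. Sci. 20 (1997), 737--744.
\bibitem[BL1]{BL1} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015), 97--157.
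\bibitem[BL2]{BL2} J. Bourgain and D. Li, \emph{Strong illposedness of the incompressible Euler equation in integer $C^m$ spaces}, Geom. Funct. Anal. 25 (2015), 1--86.
\bibitem[ChL]{ChL} D. Christodoulou and H. Lindblad, \emph{On the motion of the free surface of a liquid}, Comm. Pure Appl. Math. 53 (2000), 1536--1602.
\bibitem[CS]{CS} D. Coutand and S. Shkoller, \emph{Well-posedness of the free-surface incompressible Euler equations with or without surface tension}, J. Amer. Math. Soc. 20 (2007), 829--930.
\bibitem[E]{E} D.~G. Ebin, \emph{The equations of motion of a perfect fluid with free boundary are not well posed}, Comm. Partial Differential Equations 12 (1987), 1175--1201.
\bibitem[EM]{EM} T.~M. Elgindi and N. Masmoudi, \emph{$L^\infty$ ill-posedness for a class of equations arising in hydrodynamics}, arXiv:1405.2478.
\bibitem[FZ]{FZ} U. Frisch and V. Zheligovsky, \emph{A very smooth ride in a rough sea}, Comm. Math. Phys. 326 (2014), 499--505.
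\bibitem[IPT]{IPT} M. Ifrim, B. Pineau, and D. Tataru, \emph{Rough global solutions for 3D gravity waves with nonlocalized data}, arXiv:2611.36584.
\bibitem[IPTT]{IPTT} M. Ifrim, B. Pineau, D. Tataru, and M.~A. Taylor, \emph{Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations}, arXiv:2309.05625.
\bibitem[KO]{KO} I. Kukavica and W.~S. O\.za\'nski, \emph{Local-in-time existence of free-surface 3D Euler flow with $H^{2+\delta}$ initial vorticity in a neighborhood of the free boundary}, arXiv:2106.13961.
\bibitem[L]{L} H. Lindblad, \emph{Well-posedness for the motion of an incompressible liquid with free surface boundary}, Ann. of Math. 162 (2005), 109--194.
\bibitem[SZ]{SZ} J. Shatah and C. Zeng, \emph{Geometry and a priori estimates for free boundary problems of the Euler equation}, Comm. Pure Appl. Math. 61 (2008), 698--744.
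\bibitem[St]{St} E.~M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.
\bibitem[WZZZ]{WZZZ} C. Wang, Z. Zhang, W. Zhao, and Y. Zheng, \emph{Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary}, arXiv:1507.02478.
\bibitem[Wi]{Wi} K.-O. Widman, \emph{Inequalities for the Green function and boundary continuity of the gradient of solutions of elliptic differential equations}, Math. Scand. 21 (1967), 17--37.
\bibitem[W1]{W1} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 2-D}, Invent. Math. 130 (1997), 39--72.
\bibitem[W2]{W2} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 3-D}, J. Amer. Math. Soc. 12 (1999), 445--495.
\bibitem[ZZ]{ZZ} P. Zhang and Z. Zhang, \emph{On the free boundary problem of three-dimensional incompressible Euler equations}, Comm. Pure Appl. Math. 61 (2008), 877--940.
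\end{thebibliography}
\end{document}
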